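# The Higgs branch conjecture for reductive gauge groups with generically free matter

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the associated variety of the BRST reduction of a βγ–free fermion system by any connected reductive group is the classical Hamiltonian reduction. Apart from anomaly cancellation, the only hypothesis is that the matter contains the cotangent bundle of a generically free representation. This proves the Higgs branch conjecture for abelian gauge theories without any unimodularity assumption, for all anomaly-free framed unitary quiver theories, and for the superconformal special unitary quivers of type ADE.

## 1. Introduction

Let $G$ be a connected complex reductive group. Let $W$ be a symplectic representation with moment map $\mu$, and let $U$ be an orthogonal representation, possibly zero. Assume the anomaly condition
$$\operatorname{tr}_W(xy)-\operatorname{tr}_U(xy)=2\operatorname{tr}_{\mathfrak g}(xy)\qquad(x,y\in\mathfrak g).\tag{1}$$
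Let $A=\mathcal S(W)\otimes\mathcal F(U)$ be the tensor product of the βγ-system of $W$ and the free fermions of $U$. By (1), its relative BRST cohomology
$$V^\bullet=H^{\infty/2+\bullet}(\widehat{\mathfrak g},\mathfrak g;A)$$
is defined. Put
$$V=V^0,\qquad R_V=V/V_{(-2)}V,\qquad X_V=\operatorname{Spec}(R_V)_{\rm red},\qquad Y=(\mu^{-1}(0)/\!/G)_{\rm red}.$$
The *Higgs branch conjecture* predicts $X_V\cong Y$. It is due to Beem and Rastelli [BR] in four dimensions, where $U=0$, and to Beem and Ferrari [BF] in three.

**Previous results.**

- Arakawa, Ferrari and Möller [AFM] proved the conjecture for tori with unimodular weight matrix and $U=W$. This extended work of Ferrari and Suter [FS].
- Arakawa, Dai and Song [ADS] studied $W=T^*N$ when $G$ acts freely, with closed orbits, on an open subset of $N$. They state the conjecture in that setting. They prove it for $G=SL_n,Sp_{2n},SO_n$ when $N$ and the fermions are sums of copies of the standard representation.
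- For quivers, Coman, Shim, Yamazaki and Zhou [CSYZ] prove vanishing and embedding theorems for closely related algebras, under hypotheses on the moment map. The associated variety of a related algebra for the Jordan quiver is computed in [AKM].

**Theorem 1.** *Suppose that $W=T^*N\oplus W_1$, with $W_1$ any symplectic representation, and that a generic point of $N$ has trivial stabiliser in $G$. Then there is a canonical surjection $\rho:R_V\to\mathbb C[Y]$, Poisson on the even part, whose kernel consists of nilpotent elements. Hence*
$$X_V\cong Y$$
*as Poisson varieties. The same holds with $V^\bullet$ in place of $V$.*

We do not assume that $\mu$ is flat, that generic orbits in $N$ are closed, or that $Y$ has a symplectic resolution. In particular, Theorem 1 settles the conjecture in the whole setting of [ADS]. It also shows that $X_V$ has finitely many symplectic leaves, since $Y$ does [Lo].

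**Corollary 2.** *The conjecture holds in the following cases.*

1. *The boundary hypertoric algebra $V(\Delta)$ of [AFM], for every integer matrix $\Delta$ of full row rank. Moreover, $V(\Delta)$ is strongly finitely generated.*
2. *$G=\prod GL(v_i)$ and $W=T^*\mathrm{Rep}(\mathbf v,\mathbf w)$, for any connected quiver, any framing $\mathbf w\neq0$, and any $U$ satisfying (1). Here $X_V$ is the affine Nakajima quiver variety.*
3. *$G=\prod SL(v_i)$, $W=T^*\mathrm{Rep}(\mathbf v,\mathbf w)$ and $U=0$, for any ADE quiver with Cartan matrix $\mathsf C$ and $\mathbf w=\mathsf C\mathbf v$.*

Theorem 1 does not cover theories with a nontrivial generic stabiliser, such as $\mathcal N=4$ super Yang–Mills. Strong finite generation is proved here only for tori.

**Method.** We never construct generators of $V$. In Section 3 we realise each point of $X_V$ as an irregular vector in the BRST cohomology of a non-graded $A$-module. That step uses the contraction trick behind the faithfulness theorem of [ADS]. In Sections 4 and 5 we reduce the pole order of the module by gauge transformations, adapting the depth theory of Moy and Prasad [MP] (see also [Ya]).

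## 2. Conventions and reduction to two propositions

"Module" means weak module, with no grading assumed.

Let $\mathcal E$ be the $bc$-system of $\mathfrak g$, let $\widetilde C=A\otimes\mathcal E$, and let $Q$ be the BRST differential. Write $J^x\in A$ for the currents and $\widehat J^x=Qb^x$ for the total currents. The relative complex $C\subset\widetilde C$ is the joint kernel of the zero modes of all $b^x$ and $\widehat J^x$. For an $A$-module $M$ put
$$\mathcal H^i(M)=H^i(M\otimes\mathcal E,Q).$$
This is a $V$-module.

The generators of $A$ have weight $\frac12$, and $b,c$ have weights $1,0$. The *degree* of a homogeneous element is twice its weight. We write $a[k]=a_{(k-1)}$ for the coefficient of $t^{-k}$ in $a(t)$. Thus the bosonic generators $\phi\in W^*$ satisfy
$$[\phi[k],\phi'[l]]=\{\phi,\phi'\}\,\delta_{k+l,1}.$$

Identify $\mathbb C[W]$ with the span of the monomials in undifferentiated bosons. For $a\in\widetilde C$, let $\bar a\in\mathbb C[W]$ be obtained by discarding all other monomials. Then $\overline{Qa}$ lies in the ideal $(\mu)$. So $a\mapsto\bar a$ induces a graded algebra map $\rho:R_V\to\mathbb C[Y]$, Poisson on the even part.

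**Lemma 3.** *Every $f\in\mathbb C[W]^G$ is congruent modulo $(\mu)$ to a cocycle $\hat f\in\mathbb C[W]^G\subset C$. In particular $\rho$ is surjective.*

*Proof.* Choose a Hermitian form on $W$ compatible with the symplectic form and invariant under a compact form of $G$. Give $\mathbb C[W]$ the Fischer inner product. For $x$ in the compact Lie algebra, the adjoint of multiplication by $\mu_x$ is a nonzero multiple of the second-order operator $J^x_{(1)}$. Hence
$$\mathbb C[W]=(\mu)\oplus\bigcap_x\ker J^x_{(1)}$$
as graded $G$-modules. Let $\hat f$ be the second component of $f$. It is killed by all $J^x_{(n)}$ with $n\ge0$, so $Q\hat f=0$. ∎

Let $\chi:R_V\to\mathbb C$ be an algebra homomorphism. A *$\chi$-vector* in a $V$-module is a vector $m\ne0$ such that, for every $a\in V$ of degree $d$,
$$a[k]m=0\quad(k>d),\qquad a[d]m=\mathrm i^{d}\chi(a)m.\tag{2}$$

**Proposition A.** *Under the hypothesis of Theorem 1, for every $\chi$ there is an $A$-module $M$ such that:*

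1. *for some integer $s_0\ge1$, all $\phi[k]$ with $k>s_0$ act locally nilpotently on $M$;*
2. *$\mathcal H^i(M)=0$ for $i<0$, and $\mathcal H^0(M)$ contains a $\chi$-vector.*

**Proposition B.** *For any $(G,W,U)$ satisfying (1), if such a module exists, then $\chi(\ker\rho)=0$.*

These imply Theorem 1. Since $R_V$ has countable dimension, an element killed by every $\chi$ is nilpotent. For $V^\bullet$, note that the minimal weight in $C$ grows quadratically with the ghost number. So classes of nonzero ghost number are nilpotent in $R_{V^\bullet}$, and the statement follows from the one for $V$.

## 3. Proof of Proposition A

### 3.1. Extending modules along étale maps

Let $\mathcal O$ be a finitely generated commutative algebra. Following Borisov (see [ADS, §§2–3]), an *$\mathcal O$-loop module* is a vector space with commuting fields $f(t)$, $f\in\mathcal O$, such that $f\mapsto f(t)$ is an algebra homomorphism. Call it *nilpotent* if all $f_{(n)}$ with $n\geq0$ act locally nilpotently. A map is *$\mathcal O$-linear* if it commutes with all modes of $\mathcal O$.

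For an étale map $\mathcal O\to\mathcal O'$ we have the following principle. It also holds for fields involving fractional powers of $t$.

**(P)** *Let $T$ be an $\mathcal O$-linear map between $\mathcal O'$-loop modules. If, for some $k$, all $k$-fold commutators of $T$ with modes of $\mathcal O'$ vanish, then $T$ is $\mathcal O'$-linear.*

Indeed, by induction on $k$, the coefficients of $[T,f(t)]$ are $\mathcal O'$-linear. So $f\mapsto[T,f(t)]$ is a derivation on $\mathcal O'$. It vanishes on $\mathcal O$, hence is zero.

We consider two kinds of maps $\mathcal V\to\mathcal V'$ of $\frac12\mathbb Z_{\ge0}$-graded vertex superalgebras.

- **(a)** $\mathcal V'=\mathcal V[\delta^{-1}]$ is the localisation at an even element $\delta\in\mathcal V_0$ [ADS, §3]. Here $\mathcal O=\mathbb C[\delta]$ and $\mathcal O'=\mathbb C[\delta^{\pm1}]$.
- **(b)** $\mathcal V=(\mathcal V')^\Gamma$, where $\mathcal O'=\mathcal V'_0$ is even and finitely generated, and the finite group $\Gamma$ acts freely on $\operatorname{Spec}\mathcal O'$. Here $\mathcal O=(\mathcal O')^\Gamma$.

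Both have the following property.

**(U)** *Every $\mathcal O$-linear map from $\mathcal V$ to a nilpotent $\mathcal O'$-loop module extends uniquely to an $\mathcal O'$-linear map on $\mathcal V'$.*

In case (a), $\mathcal V'$ is obtained by inverting $\delta_{(-1)}$, which is bijective on nilpotent $\mathcal O'$-loop modules.

In case (b), (U) is Galois descent. Nilpotent loop modules are the discrete modules over functions on the space of loops with nilpotent polar part [KV]. By Hensel's lemma, lifting such a loop along an étale map is the same as lifting its value at $t=0$ modulo nilpotents. So the loop space for $\mathcal O'$ is a $\Gamma$-torsor over that for $\mathcal O$, and the equivariant module $\mathcal V'$ is induced from its invariants.

**Lemma 4.** *Let $M$ be a $\mathcal V$-module generated by $m\ne0$. In case (a), assume that some mode of $\delta$ is not nilpotent on $m$. Then there are a $\mathcal V'$-module $M'$, twisted by an element of $\Gamma$ in case (b), and a $\mathcal V$-module map $M\to M'$ that does not kill $m$.*

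*Proof. Step 1: the space $M'$.* Let $R$ be the commutative algebra generated by the modes of $\mathcal O$ on $M$. By the commutator formula, modes of elements of $\mathcal V_n$ are differential operators of order at most $n$ on the $R$-module $M$.

Choose a prime $\mathfrak p$ minimal over $\operatorname{Ann}_R(m)$. In case (a), choose it not to contain the given mode of $\delta$. Let $R'$ be the strict henselisation of $R_{\mathfrak p}$, with algebraically closed residue field $\mathbb K$. Put $M'=R'\otimes_RM$. Then $1\otimes m\ne0$, by faithful flatness over $R_{\mathfrak p}$.

Differential operators extend uniquely along the ind-étale map $R\to R'$, compatibly with composition. Given $r\in R'$ and $n$, there are finitely many $r_i\in R'$ and $q_i\in R$ such that
$$T(r\otimes v)=\sum_i r_i\otimes T(q_iv)$$
for all $T$ of order at most $n$. So truncation of fields and the Borcherds identities persist, and $M'$ is a $\mathcal V$-module.

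*Step 2: fields for $\mathcal O'$.* Elements of $\mathfrak p$ are nilpotent on $1\otimes m$ and ad-nilpotent on modes. Hence they are locally nilpotent on $M'$. Let $\bar R$ be the quotient of $R'$ by the annihilator of a finite set of nonzero vectors. Its maximal ideal $\mathfrak n$ is then nil, and the fields give a homomorphism $\mathcal O\to\bar R((t))$.

The reduction $\mathcal O\to\mathbb K((t))$ extends to $\mathcal O'\to\mathbb K((t^{1/e}))$ for some $e$. In case (a) this holds with $e=1$, by the choice of $\mathfrak p$. In case (b) it holds by Puiseux's theorem, and the monodromy of the extension is an element of $\Gamma$.

Every element of the ideal $\mathfrak n((t^{1/e}))$ is $t$-adically topologically nilpotent. So Hensel's lemma lifts the chosen extension uniquely to $\mathcal O'\to\bar R((t^{1/e}))$. By uniqueness, these lifts define commuting fields $f(t)$, $f\in\mathcal O'$, on $M'$.

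On any finite set of vectors, each of their modes agrees with an element of $R'$. Therefore modes of $\mathcal V_n$ still have order at most $n$ with respect to the modes of $\mathcal O'$.

*Step 3: locality.* We show by induction on $n$ that elements of $\mathcal V$ of weight at most $n$ are local with all $f\in\mathcal O'$, with a uniform order. Let $a\in\mathcal V_n$. Choose an integer $l\ge n$ that is a locality order for all smaller weights, and put
$$\Theta(f)=(t-s)^l[a(t),f(s)].$$
Then $\Theta$ vanishes on $\mathcal O$. By the Jacobi identity and induction, the coefficients of $\Theta(f)$ are $\mathcal O$-linear. By (P) they are $\mathcal O'$-linear.

We may therefore expand $(t-s)^l(t-s')^l[a(t),f(s)f'(s')]$ by the Leibniz rule and set $s'=s$. This shows that $(t-s)^l\Theta$ is a derivation on $\mathcal O'$. It vanishes on $\mathcal O$, so it is zero.

*Step 4: the action of $\mathcal V'$.* Mutually local twisted fields generate a vertex superalgebra $\mathcal W$ for which $M'$ is a twisted module [Li]. By Step 2, $f^1_{(j_1)}\cdots f^k_{(j_k)}a=0$ in $\mathcal W$ whenever $a\in\mathcal V_n$, $f^i\in\mathcal O'$, $j_i\ge0$ and $k>n$. Hence modes of $\mathcal V$ acting on $\mathcal W$ have finite order with respect to $\mathcal O'$, and $\mathcal W$ is a nilpotent $\mathcal O'$-loop module.

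By (U), the map $\mathcal V\to\mathcal W$ extends to an $\mathcal O'$-linear map $\Psi:\mathcal V'\to\mathcal W$. For $a\in\mathcal V$ we claim that $\Psi a_{(k)}-a_{(k)}\Psi=0$. By induction on the weight of $a$, this map is $\mathcal O$-linear. By (P) it is $\mathcal O'$-linear. It vanishes on $\mathcal V$, so it is zero by (U).

Since $\mathcal V$ and $\mathcal O'$ generate $\mathcal V'$, the map $\Psi$ is a homomorphism of vertex superalgebras. ∎

### 3.2. The free locus

Give $A$ an *auxiliary grading*: linear functions on $N$ have weight $0$, those on $N^*$ have weight $1$, and the other weights are unchanged. The differential $Q$ preserves it. Lemma 4 will be applied with this grading.

A dense $G$-stable open subset of $N$ is a $G$-torsor over a variety $S$. By [CGR, Theorem 1.1], there is a finite subgroup $\Gamma\subset G$ such that $H^1(F,\Gamma)\to H^1(F,G)$ is surjective for every field $F\supset\mathbb C$. After shrinking, $S$ is affine and the torsor is induced from a $\Gamma$-torsor $S'\to S$. Its total space is affine, so the complement is a $G$-stable hypersurface. Thus
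$$N_\delta=\{\delta\neq0\}=(G\times S')/\Gamma$$
for some semi-invariant polynomial $\delta$.

Put $A_\delta=A[\delta^{-1}]$. Let $A'$ be obtained from $A$ by replacing $\mathcal S(T^*N)$ with the chiral differential operators on $G\times S'$ defined by the étale coordinates $G\times S'\to N$. Then $A_\delta=(A')^\Gamma$.

The functions $\mathbb C[G]$ and the currents generate in $A'$ the algebra of chiral differential operators on $G$,
$$\mathcal D=\operatorname{Ind}_{\mathfrak g[[t]]}^{\widehat{\mathfrak g}}\mathbb C[G[[t]]].$$
Let $B$ be its commutant. We use the standard facts (see [AG, §§5–6])
$$A'=\mathcal D\otimes B,\qquad H^\bullet(\mathcal D\otimes\mathcal E,Q)=H^\bullet(\mathfrak g),\qquad H^{\infty/2+\bullet}(\widehat{\mathfrak g},\mathfrak g;\mathcal D)=\mathbb C.\tag{3}$$
For the first, the joint kernel of the $f_{(n)}$ with $f\in\mathbb C[G]$ and $n\ge0$ is an equivariant module on $G[[t]]$. So it equals $\mathbb C[G[[t]]]\otimes B$. By Kashiwara's lemma, the negative modes of the currents generate $A'$ freely from it. The other two are the semi-infinite Shapiro lemma.

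Let $V_\delta$ be the degree-zero relative cohomology of $A_\delta$. By (3),
$$V_\delta=B^\Gamma,\qquad B_0=\mathbb C[S'].$$

### 3.3. The centre

The polynomial $\delta$ need not be invariant, so we first enlarge $V$. If $G$ is semisimple, the algebras $V_1$ and $\mathcal K$ below both equal $V$.

Let $Z$ be the connected centre of $G$, and let $G'=[G,G]$. For $\zeta\in\mathfrak z$, let $P^\zeta\in\mathcal F(U)$ be the fermionic part of $J^\zeta$. In the rest of Section 3, $J$ and $P$ denote these central currents, and $J_n=J_{(n)}$, $P_n=P_{(n)}$. They commute with the $\mathfrak g'$-currents and satisfy
$$[J_m,J_n]=0,\qquad [J^\zeta_m,P^{\zeta'}_n]=[P^\zeta_m,P^{\zeta'}_n]=m\,\kappa(\zeta,\zeta')\,\delta_{m+n,0}.$$
Here $\kappa=\frac12\operatorname{tr}_U=\frac12\operatorname{tr}_W$ on $\mathfrak z$. This form is positive definite on the cocharacter lattice $X_*(Z)$, because $G$ acts faithfully on $N$.

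By the boson–fermion correspondence, $\mathcal F(U)$ contains the lattice vertex superalgebra $F_Z$ of $(X_*(Z),\kappa)$, with Heisenberg currents $P$. Its conformal vector is quadratic in $P$. Hence, in any $F_Z$-module, a vector killed by all $P_n$ with $n\ge0$ is killed by all $u_{(n)}$ with $u\in F_Z$ and $n\geq0$. In particular, $F_Z$ commutes with the $\mathfrak g'$-currents.

Let $G_1$ be the kernel of the action of $G$ on $F_Z$. It contains $G'$ with finite index. Replace $\delta$ by a power, so that it is $G_1$-invariant. Put
$$V_1=H^{\infty/2+0}(\widehat{\mathfrak g}',\mathfrak g';A)^{G_1}.$$
This conformal vertex superalgebra receives $J$, $F_Z$, $\mathbb C[N]^{G_1}$ and $\mathbb C[N^*]^{G_1}$. Every $Z$-weight of $V_1$ is the weight of a lattice vector $e^\zeta\in F_Z$, and some $e^\zeta_{(n)}e^{-\zeta}$ is a nonzero multiple of the vacuum. Hence $V_1$ is generated by $F_Z$ and $V_1^Z$.

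Let $\mathcal K\subset V_1$ be the commutant of $J$. Then
$$V_1^Z=\mathbb C[P_{<0}]\otimes\mathcal K,\qquad V=\mathcal K/J_{<0}\mathcal K.\tag{4}$$
To see this, apply the Stone–von Neumann lemma to the $Z$-invariant part of the relative $\mathfrak g'$-complex. It becomes $\mathbb C[J_{<0},P_{<0}]\otimes\Omega$, where $\Omega$ is the subcomplex killed by $J_{\geq0}$ and $P_{>0}$. The remaining part of $Q$ is the Koszul differential $b_{-n}\mapsto J_{-n}$, $P_{-n}\mapsto n\kappa c_{-n}$, whose cohomology is $\mathbb C$. Thus $V=H^0(\Omega)$ and $\mathcal K=\mathbb C[J_{<0}]\otimes H^0(\Omega)$, which gives (4).

Localisation at $\delta$ is exact, and the same argument applies to $A_\delta$. So $V_\delta=\mathcal K_\delta/J_{<0}\mathcal K_\delta$, where $\mathcal K_\delta$ is the commutant of $J$ in $V_1[\delta^{-1}]$.

Define $p:V_1\to R_V$ to be the natural map on $\mathcal K$, zero on $P_{<0}V_1^Z$, and zero on nonzero $Z$-weights. Then
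$$p(a_{(-k)}v)=\delta_{k,1}\,p(a)p(v)\qquad(a\in\mathcal K,\ v\in V_1,\ k\ge1).\tag{5}$$
This is clear if $v\in\mathcal K$ or if $v$ has nonzero $Z$-weight. In general, induct on the number of factors $P_{-n}$ in $v$, using $P_ja\in\mathcal K$ for $j\geq0$ and
$$[P_{-n},a_{(-k)}]=\sum_{j\ge0}\tbinom{-n}{j}(P_ja)_{(-n-k-j)}.$$

### 3.4. Construction of the module

*Step 1: a $V_1$-module.* Put $\lambda=\chi\circ p\in V_1^*$. Modes act on the full dual $V_1^*$ by the contragredient formula
$$\langle a(t)\lambda,v\rangle=\lambda\big(Y(e^{tL_1}(e^{\pi\mathrm i}t^{-2})^{L_0}a,t^{-1})v\big).$$
Since $L_1\mathcal K\subset\mathcal K$, formula (5) shows that $\lambda$ satisfies (2) for all $a\in\mathcal K$. Together with $Z$-invariance of $\lambda$, this gives $J_n\lambda=0$ for $n\ge0$.

Also $P_n\lambda=0$ for $n\ge0$. For $n>0$ this holds by the definition of $p$. For $n=0$, the weight is bounded below by a positive definite quadratic function of the $P_0$-charge. So charged elements of $\mathcal K$ are nilpotent in $R_V$ and are killed by $\chi$.

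Thus $a(t)\lambda$ is a Laurent series for $a\in\mathcal K$ and for $a\in F_Z$. The elements with this property form a vertex subalgebra. Indeed, for two such elements $a,b$, locality shows that $(t-s)^la(t)b(s)\lambda$ is bounded below in both variables for large $l$. The series $(a_{(n)}b)(s)\lambda$ are its Taylor coefficients at $t=s$.

So every $a\in V_1$ has this property. By the commutator formula, $\lambda$ generates a $V_1$-module inside $V_1^*$.

*Step 2: some mode of $\delta$ is not nilpotent on $\lambda$.* Otherwise the coefficient of $t^0$ in $\delta(t)^k\lambda$ would vanish for large $k$.

Write $\delta^k=\sum_{j\ge d}f_j$, with $f_j$ homogeneous of degree $j$ and $f_d\ne0$. Choose $v\in\mathbb C[N^*]^{G_1}$ of degree $d$ pairing nontrivially with $f_d$. The value of that coefficient on $v$ is $\sum_j\mathrm i^j\lambda(f_j[j]v)$. The terms with $j>d$ vanish by weight. The vector $f_d[d]v$ is the full contraction, a nonzero multiple of the vacuum. This is a contradiction.

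*Step 3: a $V_\delta$-module.* By Lemma 4(a), $\lambda$ has nonzero image in a $V_1[\delta^{-1}]$-module $M_1$, which we may assume it generates.

Every element of $V_1[\delta^{-1}]$ lies in a finite-dimensional $P_{\ge0}$-stable subspace. By the commutator formula and truncation, the vectors on which $P_n$ is nilpotent, for given $n>0$, therefore form a submodule. It contains $\lambda$. So $M_1$ is free over $\mathbb C[J_{<0}]$, by the Stone–von Neumann lemma.

Let $M_2\subset M_1$ be the $\mathcal K_\delta$-submodule generated by $\lambda$, and let $\mathfrak j$ be the augmentation ideal of $\mathbb C[J_{<0}]$. If $\lambda\in\mathfrak jM_2$, then $M_2=\mathfrak jM_2$, and so $\lambda\in\bigcap_k\mathfrak j^kM_1=0$. Hence $M_2/\mathfrak jM_2$ is a $V_\delta$-module generated by a $\chi$-vector.

*Step 4: an $A$-module.* Apply Lemma 4(b) to $V_\delta=B^\Gamma$. We obtain $\gamma\in\Gamma$ and a $\gamma$-twisted $B$-module $M_3$, which we may assume is generated by a $\chi$-vector $m$.

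Write $\gamma=\exp(2\pi\mathrm ih)$, with $h$ a rational cocharacter of $G$. On $\mathcal D$, replace each field $f(t)$, $f\in\mathbb C[G]$, by its right translate under $t^{\pm h}$, and leave the gauge currents unchanged. For the appropriate sign this is a $\gamma$-twisted module $\mathcal D^\gamma$; it is the twist by Li's $\Delta$-operator [Li] for the right current of $h$.

Then $M=\mathcal D^\gamma\otimes M_3$ is a $\gamma$-twisted $A'$-module, hence an untwisted $A$-module. By (3),
$$\mathcal H^\bullet(M)=H^\bullet(\mathfrak g)\otimes M_3.$$
This proves part 2 of Proposition A.

*Step 5: the pole bound.* The vector $v_0=\mathbf 1\otimes m$ generates $M$ under the modes of $A$ and of finitely many generators $q_i$ of $\mathbb C[G\times S']$. Choose $c>0$ such that every $q_i(t)v_0$ has pole order at most $c$. The coefficients of higher poles are ad-nilpotent and kill $v_0$, so they are locally nilpotent on $M$. Hence, on a fixed vector $v$, a monomial of degree $l$ in the $q_i(t)$ has pole order at most $cl+O_v(1)$.

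Each $\phi\in W^*$ acts on $\mathbb C[G\times S']$ by a derivation $\partial_\phi$. There is a constant $c'$ such that $\partial_\phi^nq_i$ is a polynomial of degree at most $c'n+1$ in the $q_j$. Moreover,
$$\operatorname{ad}(\phi[k])^n\,q_i(t)=t^{n(k-1)}(\partial_\phi^nq_i)(t).$$
Suppose $k>cc'+1$. Then for each mode $u$ of $q_i$ and each vector $v$, we get $\operatorname{ad}(\phi[k])^n(u)v=0$ for large $n$. So the vectors on which $\phi[k]$ is nilpotent form a submodule. For large $k$ it contains $v_0$. This proves part 1. ∎

## 4. Two lemmas on Weyl algebras

Let $E$ be a finite-dimensional complex symplectic space, and let $D\supset\mathbb C\oplus E^*$ be its Weyl algebra. We work in the unbounded derived category of $D$-modules. A full triangulated subcategory is *localising* if it is closed under direct sums. It is then closed under summands.

Below, $\mathbb K$ and $\mathbb K'$ denote algebraically closed extensions of $\mathbb C$. Let $L\subset E_{\mathbb K}$ be a coisotropic affine subspace. A $D_{\mathbb K}$-module is *supported on $L$* if the affine-linear functions vanishing on $L$ act locally nilpotently. These functions commute with each other. We regard such modules as $D$-modules by restriction of scalars.

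**Lemma 5.** *Let $\Lambda$ be a coisotropic linear subspace contained in the direction of $L$. Every module supported on $L$ lies in the localising subcategory generated by modules supported on translates $\xi+\Lambda_{\mathbb K'}\subset L_{\mathbb K'}$, for extensions $\mathbb K'\supset\mathbb K$.*

*Proof.* It suffices to fix the value of one linear function $\ell$ vanishing on $\Lambda$, and then to induct.

Given a module $M$, let $u\in E^*_{\mathbb K}$ act on $M[z]$ by $u+z[\ell,u]$. Then $M$ is the cone of multiplication by $z$ on $M[z]$. The operator $\eta=\ell-\partial_z$ commutes with the new action. The equations of $L$ and the operator $\ell-\eta$ act locally nilpotently.

Consider the map $M[z]\to M[z]\otimes_{\mathbb K[\eta]}\mathbb K(\eta)$. Its kernel and cokernel are direct sums of modules supported on sets $L\cap\{\ell=c\}$ with $c\in\mathbb K$. Its target is a summand of its extension to $\overline{\mathbb K(\eta)}$, which is supported on $L\cap\{\ell=\eta\}$. ∎

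**Lemma 6.** *Let $f\in\mathbb C[E]$. Let $M'$ be supported on $L'\subset E_{\mathbb K'}$, with $f|_{L'}=0$. Let $X$ lie in the localising subcategory generated by modules supported on subspaces on which $f$ is a nonzero constant. Then $R\operatorname{Hom}_D(M',X)=0$.*

*Proof.* The space $\mathfrak l'$ of affine-linear equations of $L'$ is a $\mathbb K'$-point of a Grassmannian of subspaces of $\mathbb C\oplus E^*$. Let $\Sigma$ be a smooth projective resolution of its closure over $\mathbb C$, with tautological bundle $\mathfrak l$. Every fibre $\mathfrak l_p$ consists of commuting elements. Its zero set is either empty or contained in $\{f=0\}$, because that containment is a closed condition on the locus where $1\notin\mathfrak l_p$.

We claim that the Koszul complex
$$\mathrm{Kos}(X)=\textstyle\bigwedge^\bullet\mathfrak l^*\otimes X$$
of sheaves on $\Sigma$ is acyclic. It suffices to treat a module $X$ supported on $L\subset E_{\mathbb K}$, with $f|_L$ a nonzero constant. Then $\mathrm{Kos}(X)$ comes from a bounded complex of flat sheaves on the Noetherian scheme $\Sigma_{\mathbb K}$, so we may check acyclicity on geometric fibres.

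The zero set of $\mathfrak l_p$ is disjoint from $L$. Hence $1=\ell+\ell'$, with $\ell\in\mathfrak l_p$ and $\ell'$ an equation of $L$. So $\ell$ acts invertibly on the fibre complex. It also acts null-homotopically. This proves the claim.

For a complex $\mathcal G$ of quasi-coherent sheaves on $\Sigma$, put
$$F(\mathcal G)=R\Gamma\big(\Sigma,\ D\otimes\textstyle\bigwedge^\bullet\mathfrak l\otimes\mathcal G\big),$$
with the Koszul differential given by right multiplication on $D$. For $n\gg0$, $F(\mathcal O(n))$ is the finite free complex $D\otimes H^0(\bigwedge^\bullet\mathfrak l\otimes\mathcal O(n))$. Serre duality gives
$$R\operatorname{Hom}_D(F(\mathcal O(n)),X)=R\Gamma\big(\Sigma,\mathrm{Kos}(X)\otimes\omega_\Sigma(-n)\big)[\dim\Sigma]=0.$$
These line bundles generate the derived category of $\Sigma$, and $F$ preserves sums. So $R\operatorname{Hom}_D(F(\mathcal G),X)=0$ for all $\mathcal G$.

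Take for $\mathcal G$ the direct image of the structure sheaf of $\operatorname{Spec}\mathbb K'$. Then $F(\mathcal G)=D_{\mathbb K'}/D_{\mathbb K'}\mathfrak l'$. By Kashiwara's lemma, $M'$ has a resolution by direct sums of this module. The result follows. ∎

## 5. Proof of Proposition B

### 5.1. Cells

View $\phi[k]$ as the linear function on $W((t))$ that takes the coefficient of $t^{-k}$ in $\phi(w(t))$. Fix a maximal torus $T\subset G$, with weight spaces $W_\nu$. For $x\in\mathfrak t_{\mathbb Q}$ and rational $s\ge1$, put
$$W_{x,s}=\prod_{k\le s+\nu(x)}W_\nu t^{-k}\subset W((t)).$$
Define $W_{x,<s}$ and $W_{x,=s}$ using $<$ and $=$ in place of $\le$. We use the same notation over any $\mathbb K$. The subspace $W_{x,<s}$ is coisotropic, since $2s>1$.

Let $\mathbb G\subset G(\mathbb K[t^{\pm1}])$ be generated by the elements $\exp(ct^ne_\alpha)$, for root vectors $e_\alpha$. A *cell of level $s$* is an affine subspace
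$$g(\xi+W_{x,<s}),\qquad g\in\mathbb G,\quad \xi\in W_{x,=s}.$$
Put $\xi_1=\xi(1)\in W_{\mathbb K}$, so that $\xi=t^{-s}t^{-x}\xi_1$. If $f\in\mathbb C[W]^G$ has degree $d$, then on this cell
$$f(w(t))=f(\xi_1)\,t^{-sd}+(\text{higher powers of }t).\tag{6}$$
In particular, $f(\xi_1)=0$ unless $sd\in\mathbb Z$.

Call the cell *terminal* if $s=1$, or if $\xi_1$ is not in the null cone of $W$.

**Lemma 7.** *There is a positive integer $e$, depending only on the weights of $W$, with the following property. Every non-terminal cell $g(\xi+W_{x,<s})$ is contained in some $gg'W_{x',s'}$, with $g'\in\mathbb G$, $1\le s'<s$ and $s'\in\frac1e\mathbb Z$. For given $(x,s)$, finitely many pairs $(x',s')$ suffice, and the powers of $t$ occurring in $g'$ are bounded.*

*Proof.* Put $\sigma=\exp(2\pi\mathrm ix)$ and $H=(G^\sigma)^\circ$. The roots of $H$ are the roots $\alpha$ with $\alpha(x)\in\mathbb Z$. The vector $\xi_1$ is an eigenvector of $\sigma$.

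Suppose $\xi_1\neq0$. By [Ke], its line has a canonical optimal parabolic subgroup, each maximal torus of which contains a cocharacter contracting $\xi_1$ to $0$. The element $\sigma$ normalises this parabolic, so it lies in one of its maximal tori. Hence some contracting cocharacter lies in $H$.

There are therefore $l\in[H,H](\mathbb K)$ and $y\in X_*(T)$ with $l\xi_1\in\bigoplus_{\nu(y)>0}W_\nu$. This is trivially true if $\xi_1=0$.

Put $g'^{-1}=t^{-x}l\,t^{x}\in\mathbb G$. Then
$$g'^{-1}(\xi+W_{x,<s})\subset W_{x,<s}+\bigoplus_{\nu(y)>0}(W_{x,=s})_\nu=:\bigoplus_\nu t^{-k_\nu}W_\nu[[t]].$$
For small $\epsilon>0$ we have $k_\nu-\nu(x+\epsilon y)<s$ for all $\nu$. Now minimise $s'$ over all $(x',s')$ subject to
$$s'\ge1,\qquad s'+\nu(x')\ge k_\nu\quad\text{for all }\nu.$$
The minimum is less than $s$. This linear program has a fixed integer matrix and integer right-hand sides, so its minimum has bounded denominator by Cramer's rule. For given $(x,s)$, only finitely many tuples $(k_\nu)$ occur, and we fix one optimal solution for each. ∎

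### 5.2. Cohomology on a cell

An $A_{\mathbb K}$-module is *supported on a cell* if the affine-linear equations of the cell, viewed as operators, act locally nilpotently.

**Lemma 8.** *Let $M$ be supported on $g(\xi+W_{x,<s})$.*

1. *If $\mu(\xi_1)\ne0$, then $\mathcal H^\bullet(M)=0$.*
2. *Let $a\in C$ be an even cocycle of ghost number $0$ and degree $d$. On $\mathcal H^\bullet(M)$, the operator $a[k]$ is locally nilpotent for $k>sd$, and $a[k]-\bar a(\xi_1)$ is locally nilpotent for $k=sd$.*

*Proof.* We first remove $g$. Put $u=c\,\widehat J^{e_\alpha}_{(n)}$. The operator $\operatorname{ad}u$ is a derivation of the products of fields on $M\otimes\mathcal E$. It is nilpotent on each field of $\widetilde C$, since it raises the $T$-weight by $\alpha$ without raising the conformal weight.

So applying $\exp(\operatorname{ad}u)$ to all fields gives a new $\widetilde C$-module structure, whose support is moved by $\exp(-ct^ne_\alpha)$. Since $u=[Q,c\,b^{e_\alpha}_{(n)}]$, this twist fixes $Q$ and changes modes of cocycles only by null-homotopic operators. We may therefore work in a $\widetilde C_{\mathbb K}$-module supported on $\xi+W_{x,<s}$.

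Say that a field has *charge* $\nu$ if $T$ acts on it by $-\nu$, as it does on $(W_\nu)^*$. Put $\tilde\phi(t)=\phi(t)-\phi(\xi(t))$. Choose $s'\in(\frac12,s)$ so close to $s$ that, for integers $k$ and weights $\nu$ of $W$, the inequality $k>s'+\nu(x)$ implies $k\ge s+\nu(x)$. For generators of charge $\nu$, define the *excess* of a mode by
$$\operatorname{exc}\tilde\phi[k]=k-\nu(x)-s',\qquad \operatorname{exc}\psi[k]=k-\nu(x)-\operatorname{wt}\psi,$$
where $\psi$ is a fermion or a ghost.

Two modes with nonzero bracket have total excess at most $0$. So the modes of positive excess supercommute. Each is locally nilpotent, and all but finitely many kill any given vector. Moving them to the right in a product creates only contraction terms of equal or larger total excess. Consequently, each vector is killed by all products of modes of sufficiently large total excess.

Now take a monomial in $\widetilde C$ of ghost number $0$, degree $d$ and charge $\nu$, with $p$ bosonic factors. Substitute $\phi=\tilde\phi+\phi(\xi)$ in its mode $[k]$. A term containing $p'$ factors $\tilde\phi$ has total excess
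$$(k-\nu(x)-sd)+(d-p)(s-\tfrac12)+p'(s-s').$$
Suppose $k\ge sd+\nu(x)$. This expression takes finitely many values. It is positive unless $k=sd+\nu(x)$, $p=d$ and $p'=0$. In that case the monomial lies in $\mathbb C[W]$, and the term is its value at $\xi_1$. Taking $\nu=0$ proves part 2.

For part 1, choose a $T$-weight vector $y\in\mathfrak g$ with $\mu_y(\xi_1)\ne0$, and let $\nu$ be the charge of $\widehat J^y$. Then $\mu_y(\xi(t))=\mu_y(\xi_1)t^{-k}$, where $k=2s+\nu(x)$ is an integer. By the computation above, $\widehat J^y[k]-\mu_y(\xi_1)$ is locally nilpotent on the complex. So the chain map $\widehat J^y[k]=[Q,b^y[k]]$ is both invertible and null-homotopic. ∎

### 5.3. Reduction to terminal cells

Let $M$ be as in Proposition A. It is supported on $W_{0,s_0}$.

Starting from $W_{0,s_0}$, alternate two operations: subdivide a space $gW_{x,s}$ into cells of level $s$, and enlarge each non-terminal cell by Lemma 7. The level decreases in $\frac1e\mathbb Z$, so the number of steps is bounded. By the last assertion of Lemma 7, all subspaces that occur, over all fields, lie in $t^{-r}W[[t]]$ for a single $r$. Being coisotropic, they descend to
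$$E=t^{-r}W[[t]]/t^{r}W[[t]].$$
Let $D$ be the Weyl algebra of $E$. From now on we consider only cells in $t^{-r}W[[t]]$.

By the Stone–von Neumann lemma, an $A$-module on which all $\phi[k]$ with $k>r$ are locally nilpotent has the form
$$X^\sharp=X\otimes\mathbb C[\phi[k]:k\le-r]\otimes\mathcal F(U)$$
for a $D$-module $X$. Write $M=X_0^\sharp$.

For a complex $X$ of $D$-modules, let $\Phi^\bullet(X)$ be the cohomology of the total complex $(D^\sharp\otimes\mathcal E)\otimes_DX$. The first factor is a complex of free right $D$-modules, and $D$ has finite global dimension. So $\Phi$ is a cohomological functor on the derived category. It preserves sums, carries a natural action of the modes of $V$, and equals $\mathcal H^\bullet(X^\sharp)$ on modules.

By Lemmas 5 and 7, $X_0$ lies in the localising subcategory generated by modules supported on terminal cells.

### 5.4. Conclusion

Choose homogeneous generators $f_i$ of $\mathbb C[W]^G$, of degrees $d_i>0$. List the pairs $(i,k)$ with $d_i<k\le s_0d_i$ as
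$$(i_1,k_1),\dots,(i_n,k_n),$$
in non-increasing order of $k/d_i$. Let $F_j(w)$ be the coefficient of $t^{-k_j}$ in $f_{i_j}(w(t))$. We regard $F_j$ as a polynomial on $E$ through the splitting $E\cong\bigoplus_{-r\le l<r}Wt^l$. Using Lemma 3, put
$$\theta_j=\hat f_{i_j}[k_j].$$

Assign a *type* to each terminal cell of level $s\le s_0$. If $s>1$, it is the least $j$ with $k_j=sd_{i_j}$ and $f_{i_j}(\xi_1)\ne0$. If $s=1$, it is $n+1$. By (6), $F_j$ is a nonzero constant on each cell of type $j$, and it vanishes on cells of larger type.

Let $\mathscr T_j$ be the localising subcategory generated by modules supported on cells of type $j$. Let $\mathscr T_{>j}$ be generated by the $\mathscr T_l$ with $l>j$. Then:

- $\operatorname{Hom}(\mathscr T_{>j},\mathscr T_j)=0$, by Lemma 6.
- $\theta_j$ is bijective on $\Phi(\mathscr T_j)$ and locally nilpotent on $\Phi(\mathscr T_{>j})$.

The second statement holds on generators by Lemma 8: either $\mu(\xi_1)\neq0$ and the cohomology vanishes, or $\hat f_i(\xi_1)=f_i(\xi_1)$ for all $i$. Both properties pass to cones and sums.

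By the first statement, extensions of objects of $\mathscr T_j$ by objects of $\mathscr T_{>j}$ form a localising subcategory, which must be $\mathscr T_{>j-1}$. Starting from $X_0\in\mathscr T_{>0}$, we obtain exact triangles
$$X_j\to X_{j-1}\to X_j',\qquad X_j\in\mathscr T_{>j},\quad X_j'\in\mathscr T_j\qquad(1\le j\le n).$$
Localise the long exact sequence at $\theta_j$. By the second statement,
$$\Phi^i(X_j')\cong\Phi^i(X_{j-1})[\theta_j^{-1}]$$
as $\mathbb C[\theta_j]$-modules. Since $\Phi^{<0}(X_0)=0$, induction on $j$ gives $\Phi^{<0}(X_j)=0$ and identifies $\Phi^0(X_j)$ with the $\theta_j$-power torsion in $\Phi^0(X_{j-1})$.

Let $m\in\Phi^0(X_0)$ be a $\chi$-vector. Every $\theta_j$ kills $m$, because $k_j>d_{i_j}$. Hence $m\in\Phi^0(X_n)$, where $X_n\in\mathscr T_{n+1}$ is generated by modules on cells of level $1$.

Let $a$ be an even cocycle of degree $d$ representing an element of $\ker\rho$. Then $\bar a$ vanishes on $\mu^{-1}(0)$. By Lemma 8 with $s=1$, the operator $a[d]$ is locally nilpotent on $\Phi(X_n)$. But $a[d]m=\mathrm i^d\chi(a)m$, so $\chi(a)=0$. Odd elements are killed by $\chi$ automatically.

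This proves Proposition B, and with it Theorem 1. ∎

## 6. Proof of Corollary 2

**Tori.** Replace $G$ by its image in $GL(N)$. This changes neither the BRST complex nor $Y$. A faithful torus action is generically free, so Theorem 1 applies.

For finite generation, note that $V_1^Z=A^G$. Identity (5), for $v\in A^G$, holds for $a\in\mathcal K$ and trivially for $a=P^\zeta$. The set of $a$ for which it holds is closed under derivatives and normally ordered products. By (4) it is therefore all of $A^G$. So $p$ induces a surjective algebra map $R_{A^G}\to R_V$.

Creutzig and Linshaw [CL] proved that the invariants of a free field algebra under a reductive group preserving its tensor factors are strongly finitely generated. Hence $R_V$ is finitely generated, and $V$ is strongly finitely generated.

**Quivers.** Let $N=\mathrm{Rep}(\mathbf v,\mathbf w)$ and $G=\prod GL(v_i)$, with all $v_i>0$ and $\mathbf w\neq0$. The form $\beta=\operatorname{tr}_N-\operatorname{tr}_{\mathfrak g}$ is
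$$\beta(z,z)=\sum_i(\mathbf w-\mathsf C\mathbf v)_i\operatorname{tr}z_i^2+\sum_{i,j}\mathsf C_{ij}\operatorname{tr}z_i\operatorname{tr}z_j.$$
It is positive semidefinite on $\mathfrak t_{\mathbb R}$. In case 2 this holds because $\beta=\frac12\operatorname{tr}_U$. In case 3 it holds because $\mathsf C$ is positive definite. We show that this forces $G$, and hence also $\prod SL(v_i)$, to act generically freely on $N$. The argument follows the index method of [AVE].

The annihilator $\mathfrak h\subset\mathfrak g$ of a point of $N$ is closed under matrix multiplication, and the stabiliser of the point is $G\cap(1+\mathfrak h)$. Suppose $\mathfrak h\neq0$ at every point. Then each $\mathfrak h$ contains a nonzero idempotent or nilpotent element.

Such elements form finitely many conjugacy classes. So for one of them, say $\varepsilon$, the map $G\times N^\varepsilon\to N$ is dominant, where $N^\varepsilon=\ker(\varepsilon|_N)$. At a generic $v\in N^\varepsilon$, its differential
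$$\mathfrak g\oplus N^\varepsilon\to N,\qquad(z,v')\mapsto zv+v',$$
is surjective and commutes with $\varepsilon$.

If $\varepsilon$ is idempotent, comparing eigenspaces gives $\beta(\varepsilon,\varepsilon)\le0$. By semidefiniteness, $\beta(\varepsilon,\zeta)=0$, where $\zeta$ is the central component of $\varepsilon$. This says $\operatorname{tr}_N(\zeta^2)=0$. The quiver is connected and framed, so $\zeta=0$. Then all $\operatorname{tr}\varepsilon_i$ vanish, and $\varepsilon=0$, a contradiction.

If $\varepsilon$ is nilpotent, complete it to an $\mathfrak{sl}_2$-triple with semisimple element $h$. In any representation,
$$\operatorname{tr}h^2=2\sum_{k\ge1}k\operatorname{rk}\varepsilon^k.$$
The surjection gives $\operatorname{rk}(\varepsilon^k|_N)\le\operatorname{rk}(\varepsilon^k|_{\mathfrak g})$ for all $k\geq1$. The inequality is strict for $k=1$, because $\varepsilon\in[\varepsilon,\mathfrak g]$ maps to $0$. So $\beta(h,h)<0$, again a contradiction.

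Theorem 1 now gives cases 2 and 3. ∎

For quivers of type $A$ or $\widetilde A$, including the Jordan quiver, the form $\mathsf C$ is a sum of squares of integral linear forms. The formula for $\beta$ then shows that a representation $U$ satisfying (1) exists whenever $\mathbf w-\mathsf C\mathbf v\ge0$: take a sum of standard representations, characters, and their duals. So case 2 includes all ADHM theories and the theories $T[SU(n)]$.
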